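\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bA}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fS}{\mathfrak S}
\newcommand{\bnu}{{\boldsymbol\nu}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hilb}{Hilb}
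\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\id}{id}

\begin{document}
\title{The derived category of the moduli space of parabolic connections on $\bP^1$ minus $n$ points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a semiorthogonal decomposition of the derived category of the moduli space of rank two parabolic connections on $\bP^1$, for every number $n\ge4$ of poles and all nonresonant exponents. Its components are categories of twisted $D$-modules on non-separated symmetric powers of $\bP^1$ of dimensions $n-3,n-5,\dots$, and its kernels are the symmetric products of the universal connection. As a consequence, the conjectural Fourier--Mukai equivalence with the doubled projective space $P^\vee$ is false for every $n\ge5$. We also disprove the partially compactified Radon transform conjecture, and prove a corrected version, which identifies our components with the strata of the automorphic category.
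\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Overview}
Let $\cM$ be the moduli stack of $\mathfrak{sl}_2$-connections on $\bP^1$ with $n$ simple poles and fixed exponents. It is the phase space of a Garnier system, and has dimension $2d$, where $d:=n-3$. For $n=4$, Arinkin \cite{A01} identified sheaves on $\cM$ with twisted $D$-modules on a projective line with four doubled points. The kernel is the universal connection itself. Arinkin and Fedorov \cite{AF12} treated the irregular analogue.

Following ideas of Arinkin, Matsubara \cite{Mat25} proposed an equally explicit statement for every $n$. He doubles $\Sym^d\bP^1$ along $n$ hyperplanes to get a scheme $P^\vee$, and takes as kernel the $d$-th symmetric product of the universal connection. He conjectures that twisted $D$-modules on $P^\vee$ are equivalent both to sheaves on $\cM$ \cite[Conjecture 6.6]{Mat25} and, by a Radon transform, to twisted $D$-modules on the moduli space of parabolic bundles \cite[Conjecture 6.5]{Mat25}. As evidence he proves, for $n=5$, that the fibers of the kernel are orthogonal over a dense open subset.

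We determine what this transform does for all $n$. Both conjectures fail as soon as $n\ge5$, and two corrections are needed. The hyperplanes must be doubled independently, which gives $2^n$ charts instead of two. Moreover, the symmetric powers of degrees $d-2,d-4,\dots$ also contribute. With these corrections we obtain a full semiorthogonal decomposition. It holds also for the nonresonant exponents which admit reducible connections, a case excluded in \cite{A01,Mat25}.

The statement resembles the decomposition of coherent sheaves on the moduli space of stable rank two bundles into symmetric powers of the curve \cite{TT24,Tev23}. Several ideas in the proof come from earlier work. The degeneration to Higgs bundles is the method of \cite{A01,Mat25}, and our weight estimate follows Teleman \cite{Tel00}. The completeness argument is inspired by Lysenko's geometric Rankin--Selberg method \cite{Ly02} and by Markman's description of the diagonal \cite{Mar02}. The use of Fourier and Radon transforms goes back to Drinfeld \cite{Dr83} and, in genus zero, to Frenkel \cite{Fr95}.

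\subsection{Summary of main results}
Fix distinct points $t_1,\dots,t_n\in\bP^1$ with $n\ge4$, and put $D=t_1+\dots+t_n$. Fix $\nu_1,\dots,\nu_n\in\bC$ with $2\nu_i\notin\bZ$. We call $\bnu$ \emph{generic} if, in addition, $\sum\pm\nu_i\notin\bZ$ for all choices of signs.

\begin{Def}
A $\bnu$-$\mathfrak{sl}_2$-parabolic connection is a rank two bundle $L$ on $\bP^1$ with a connection $\nabla\colon L\to L\otimes\Omega^1(D)$ and a horizontal trivialization of $\det L$, such that the residue at $t_i$ has eigenvalues $\pm\nu_i$. We denote the eigenlines by $l_i^\pm$, and put $l_i=l_i^+$.
\end{Def}

Fix rational weights $w_i$ with $\sum|w_i-\frac12|<\frac12$ and $\sum\pm w_i\notin\bZ$ for all signs. A connection is \emph{stable} if every $\nabla$-invariant line subbundle $L_0$ satisfies
\[
\Stab(L_0):=-2\deg L_0+\sum_{l_i\ne L_0|_{t_i}}w_i-\sum_{l_i=L_0|_{t_i}}w_i>0 .
\]
For generic $\bnu$ this condition is empty. The stack $\cM$ of stable connections is a $\mu_2$-gerbe over a smooth quasi-projective variety $M$ of dimension $2d$ \cite{IIS06}. Its derived category is the sum of the parts $\cD_{qc}(\cM)^\pm$ on which $-1\in\mu_2$ acts by $\pm1$. Tensoring with $l_1$ exchanges them, so each is equivalent to $\cD_{qc}(M)$. We write $\cD$ for the part of sign $(-1)^d$.

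Let $Z_i\subset\Sym^k\bP^1=\bP^k$ be the hyperplane of divisors containing $t_i$.

\begin{Def}
The scheme $X_k$ is glued from copies of $\bP^k$ indexed by $\eta\in\{+,-\}^n$. The copies $\eta$ and $\eta'$ are identified along the complement of $\bigcup_{\eta_i\ne\eta_i'}Z_i$.
\end{Def}

Thus $X_0$ is a point, and $X:=X_1$ is the line with each $t_i$ replaced by two points $t_i^\pm$. The scheme $P^\vee$ is the open subset of $X_d$ formed by the two charts $(+,\dots,+)$ and $(-,\dots,-)$. Let $Z_i^\pm\subset X_k$ be the two divisors over $Z_i$, and let $D_\bnu$ be the TDO ring attached to $\sum\nu_i([Z_i^+]-[Z_i^-])$.

For $u\in\bP^1$, let $\xi_u$ be the bundle on $\cM$ with fiber $L_u$. A point of $X_k$ is a \emph{signed divisor} $x=\sum_{u\notin D}m_uu+\sum_im_it_i^{\eta_i}$ of degree $k$. We attach to it the vector bundle
\[
V_x:=\bigotimes_{u\notin D}\Sym^{m_u}\xi_u\otimes\bigotimes_i(l_i^{\eta_i})^{\otimes m_i}.
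\]

Let $\cK$ be the minimal extension of the universal connection to a family of $D_\bnu$-modules on $\cM\times X$ (see \S\ref{s:kernel}). Let $Y_k\subset X^k$ be the open set of tuples which do not contain both $t_i^+$ and $t_i^-$ for any $i$. The quotient map by $\fS_k$ is a finite morphism $\pi\colon Y_k\to X_k$. The family $\cK^{(k)}:=(\pi_+\cK^{\boxtimes k})^{\fS_k}$ has fiber $V_x$ at $x$, and defines a functor
\[
\Psi_k\colon\cD\to\cD(X_k,D_\bnu),\qquad F\mapsto R\Gamma(\cM,F\otimes\cK^{(k)}).
\]
Our main theorem is the following.

\begin{Thm}\label{main}
Let $k$ and $l$ range over the nonnegative integers among $d,d-2,d-4,\dots$. There are fully faithful functors $\Phi_k\colon\cD(X_k,D_\bnu)\to\cD$, commuting with direct sums, which give a semiorthogonal decomposition
\[
\cD=\bigl\langle\,\cD(X_{n-3},D_\bnu),\ \cD(X_{n-5},D_\bnu),\ \cD(X_{n-7},D_\bnu),\ \dots\bigr\rangle .
\]
We have $\Psi_k\Phi_k\simeq\id$ and $\Psi_l\Phi_k=0$ for $l\ne k$. In particular, every $F\in\cD$ has a finite filtration with quotients $\Phi_k\Psi_kF$. The functor $\Phi_d$ is right adjoint to $\Psi_d$.
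\end{Thm}

Now suppose $\bnu$ is generic. Minimal extension commutes with exterior products and finite direct images. Hence $\cK^{(d)}|_{P^\vee}$ is the kernel $\xi_\bnu$ of \cite{Mat25}, and the transform with this kernel is $L'(F)=\Psi_d(F)|_{P^\vee}$. (It vanishes on the part of $\cD_{qc}(\cM)$ complementary to $\cD$.) Let $P_{-1}$ be the smooth non-separated moduli scheme of indecomposable quasi-parabolic bundles of rank two and degree $-1$ \cite[\S3]{LS15}.

\begin{Thm}\label{false}
Suppose $\bnu$ is generic and $n\ge5$.
\begin{itemize}
\item[(1)] The triangulated category $\cD(P^\vee,D_\bnu)$ is not equivalent to $\cD_{qc}(\cM)^\pm$, nor to the derived category of modules over any TDO ring on $P_{-1}$.
\item[(2)] The functor $L'$ is a Verdier localization. For $n=5$ its kernel is equivalent to $\cD(\bC)^{21}$, and is generated by the line bundles $\cO_\cM$ and $l_i^+\otimes l_j^-$, $i\ne j$.
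\end{itemize}
\end{Thm}

The components in Theorem \ref{main} have an automorphic meaning. Let $P^{(j)}_{-1}\subset P_{-1}$ be the stratum on which the underlying bundle $E$ is $\cO(j)\oplus\cO(-1-j)$. These strata, for $0\le2j\le d$, cover $P_{-1}$ \cite[\S3]{LS15}. Let $D_\lambda$ be the TDO ring on $P_{-1}$ attached to $\lambda=\sum\nu_i[\,l_i^{\otimes2}\otimes(\det E_{t_i})^{-1}]$.

\begin{Thm}\label{radon}
If $\bnu$ is generic and $0\le2j\le d$, then a Fourier transform gives an equivalence
\[
\cD(P_{-1}^{(j)},D_\lambda)\simeq\cD(X_{d-2j},D_\bnu).
\]
\end{Thm}

\subsection{Proof of Theorem \ref{main}}\label{s:proof}
Let $\cA_k$ be the $\fS_k$-equivariant derived category of $D_\bnu^{\boxtimes k}$-modules on $X^k$. We factor $\Psi_k=\rho_kT_k$, where
\[
T_kF:=R\Gamma(\cM,F\otimes\cK^{\boxtimes k})\in\cA_k,\qquad \rho_kN:=(\pi_+(N|_{Y_k}))^{\fS_k}.
\]
The fiber of $\cK^{\boxtimes k}$ at $y\in X^k$ is a tensor product $\cK_y$ of bundles $\xi_u$ and $l_i^\pm$. The Clebsch--Gordan rule and the relation $l_i^+\otimes l_i^-\simeq\cO$ give
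\begin{equation}\label{CG}
\cK_y\simeq\bigoplus V_z,\qquad \deg z\in\{k,k-2,\dots\}.
\end{equation}
A summand of degree $k$ occurs only if $y\in Y_k$. In that case there is exactly one, namely $V_{\pi(y)}$.

By Lemma \ref{functors}, $\rho_k$ has a fully faithful right adjoint $\iota_k$, and $T_k$ has a left adjoint $T_k^L$. Put $\Phi_k:=T_k^L\iota_k$. The same lemma shows that $\Phi_k$ sends the delta module $\delta_x$ to $V_x^\vee[k]$. The geometry enters through two propositions.

\begin{Prop}[Orthogonality]\label{orth}
If $x,y$ are signed divisors of degree at most $d$, then $R\Hom(V_x,V_y)=0$ for $x\ne y$, and $R\Hom(V_x,V_x)$ consists of the scalars.
\end{Prop}

\begin{Prop}[Completeness]\label{complete}
If $F\in\cD$ and $T_dF=0$, then $F=0$.
\end{Prop}

\begin{proof}[Proof of Theorem \ref{main}]
Let $x$ be a geometric point of $X_k$. The fiber of $T_l\Phi_k\delta_x$ at $y$ is $R\Hom(V_x,\cK_y)[k]$. By \eqref{CG} and Proposition \ref{orth}, it vanishes if $l<k$. If $l=k$, it vanishes unless $y\in\pi^{-1}(x)$, where it is one-dimensional. By Kashiwara's lemma, the source and the target of the unit $\iota_k\delta_x\to T_k\Phi_k\delta_x$ are therefore both $\bigoplus_{y\in\pi^{-1}(x)}\delta_y$ as $D$-modules. The unit is nonzero and $\fS_k$-equivariant, so it is an isomorphism. Finally, the fiber of $\Psi_l\Phi_k\delta_x$ at $z\in X_l$ is $R\Hom(V_x,V_z)[k]$, which vanishes for $l\ne k$.

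All these functors commute with direct sums, and delta modules generate (Lemma \ref{fibers}). Hence
\begin{equation}\label{units}
T_k\Phi_k\simeq\iota_k,\qquad T_l\Phi_k=0\ \ (l<k),\qquad \Psi_l\Phi_k=0\ \ (l\ne k).
\end{equation}
In particular $\Psi_k\Phi_k\simeq\rho_k\iota_k\simeq\id$. By adjunction,
\[
R\Hom(\Phi_lN,\Phi_kN')=R\Hom(\iota_lN,T_l\Phi_kN').
\]
This equals $R\Hom(N,N')$ for $l=k$ and vanishes for $l<k$. So the $\Phi_k$ are fully faithful with semiorthogonal images.

The objects which have a filtration of the required form make up a triangulated subcategory closed under direct sums. By \eqref{CG} it contains $\cK_y^\vee[d]=T_d^L\Ind\delta_y$ for all $y\in X^d$, where $\Ind$ is induction from the trivial group to $\fS_d$. Hence it contains the image of $T_d^L$. By Proposition \ref{complete}, $T_d^L$ takes compact generators of $\cA_d$ to compact generators of $\cD$, so this subcategory is all of $\cD$. The projection $\Psi_d$ onto the first component is then left adjoint to its embedding $\Phi_d$.
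\end{proof}

\subsection{Outline of the paper}
Section \ref{s:D} contains the facts about $D$-modules used above. In Section \ref{s:H} we degenerate to Higgs bundles and prove a vanishing theorem for divisors which are not divisible by two. In Section \ref{s:R} we resolve skyscraper sheaves on $\cM$, and prove Propositions \ref{complete} and \ref{orth}. Theorems \ref{radon} and \ref{false} are proved in Section \ref{s:L}.

\section{Twisted $D$-modules on the schemes $X_k$}\label{s:D}
This section constructs the kernel $\cK$ and the adjoint functors $\iota_k$ and $T_k^L$.

\subsubsection*{Notations}
Derived categories are unbounded. Our arguments are valid over every algebraically closed field $\bF\supset\bC$, and all our functors commute with extension and restriction of scalars. When we fix a geometric point with values in $\bF$, we tacitly extend scalars to $\bF$.

We use left $D$-modules. We write $f^\dagger$ for the derived $\cO$-module pullback, $f_+$ for the direct image, and $N_x$ for the derived $\cO$-module fiber. The schemes carrying $D$-modules are smooth and quasi-compact with affine diagonal. The usual formalism \cite{HTT08} applies to them by gluing. On such a scheme $Y$ we have
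\begin{equation}\label{delta}
R\Hom(\delta_x,N)=N_x[-\dim Y].
\end{equation}

\subsection{Fibers and supports}
\begin{Lem}\label{fibers}
Let $N$ be a complex of twisted $D$-modules on $Y$.
\begin{itemize}
\item[(1)] If $N_x=0$ for all geometric points $x$, then $N=0$.
\item[(2)] The modules $\delta_x$, for all geometric points $x$, generate the derived category under cones and direct sums.
\item[(3)] Suppose $N\ne0$ lies in degrees $\le a$, and all its fibers lie in degrees $\ge0$. Then $N_x\ne0$ at some point $x$ of codimension at most $a$.
\end{itemize}
\end{Lem}
\begin{proof}
The residue fields of a noetherian scheme generate its quasi-coherent derived category and detect zero objects. This is \cite{Ne92} for affine schemes, and follows in general from a finite affine cover. It gives (1), and applying $D\otimes_\cO-$ gives (2).

For (3), choose a scheme point $x$ with $N_x\ne0$ of minimal codimension $c$. Then $N$ vanishes on the punctured spectrum of $\cO_{Y,x}$, so the stalks of its cohomology sheaves at $x$ are $\mathfrak m_x$-power torsion. By Kashiwara's lemma, such a $D$-module is freely generated from its socle by $c$ transversal derivations. The Koszul complex shows that its derived fiber lies in degree $-c$. Thus $N_x$ lies in degrees $\le a-c$, and $c\le a$.
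\end{proof}

\subsection{The universal family}\label{s:kernel}
Let $z$ be a local coordinate at $u\in\bP^1$. Since $2\nu_i\notin\bZ$, solving the gauge equation order by order identifies the universal connection over the formal disc at $u$ with
\begin{equation}\label{formal}
\begin{aligned}
&\bigl(\xi_u[[z]],\ \mathrm d\bigr)&&\text{if }u\notin D,\\
&\bigl((l_i^+\oplus l_i^-)[[z]],\ \mathrm d+\operatorname{diag}(\nu_i,-\nu_i)\,\mathrm dz/z\bigr)&&\text{if }u=t_i.
\end{aligned}
\end{equation}
Near $t_i^\pm\in X$, the ring $D_\bnu$ is generated by $\cO$ and $\partial_z\mp\nu_i/z$. (The opposite sign convention amounts to exchanging the sheets.) Let $p\colon X\to\bP^1$ be the projection. The minimal extension $\cK$ is the subsheaf of $p^*L(*D)$ whose sections have expansion at $t_i^\pm$ in
\begin{equation}\label{K}
l_i^\pm[[z]]\oplus l_i^\mp((z)).
\end{equation}
It is $\cO$-flat. Its fiber is $\xi_u$ at $u\notin D$, and $l_i^\pm$ at $t_i^\pm$.

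\subsection{Adjoint functors}
\begin{Lem}\label{functors}
Let $y\in X^k$ have stabilizer $\fS_y$, and let $x\in X_k$.
\begin{itemize}
\item[(1)] If $y\in\pi^{-1}(x)$, then $(\rho_kN)_x=(N_y)^{\fS_y}$.
\item[(2)] The functor $\rho_k$ has a fully faithful right adjoint $\iota_k$, which commutes with direct sums, and $\iota_k\delta_x=\bigoplus_{y\in\pi^{-1}(x)}\delta_y$.
\item[(3)] The functor $T_k$ has a left adjoint $T_k^L$, which preserves compact objects. We have $T_k^L\Ind\delta_y=\cK_y^\vee[k]$ and $T_k^L\iota_k\delta_x=V_x^\vee[k]$.
\end{itemize}
\end{Lem}
\begin{proof}
The finite map $\pi$ pulls $D_\bnu$ back to $D_\bnu^{\boxtimes k}$. Statement (1) is base change for $D$-modules, which involves only the reduced fiber.

The right adjoint of $\rho_k$ is $\pi^\dagger$ followed by the direct image along $Y_k\subset X^k$. The trace identifies $(\pi_+\cO)^{\fS_k}$ with $\cO$. By the projection formula the counit $\rho_k\iota_k\to\id$ is an isomorphism. Base change gives the formula for $\iota_k\delta_x$.

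The category $\cA_k$ has compact generators
\[
G=\Ind\bigl(D_\bnu^{\boxtimes k}\otimes(\cL_1\boxtimes\dots\boxtimes\cL_k)^{-1}\bigr),
\]
where the $\cL_j$ are line bundles on $X$. For these,
\[
R\Hom(G,T_kF)=R\Gamma\Bigl(\cM,\ F\otimes\bigotimes_jR\Gamma(X,\cK\otimes\cL_j)\Bigr).
\]
Compute $Rp_*(\cK\otimes\cL_j)$ near $t_i$ from the two sheets. By \eqref{K}, the sum of the two submodules is $L(*D)$ and their intersection is a lattice in it. So $Rp_*(\cK\otimes\cL_j)$ is a vector bundle on $\cM\times\bP^1$, and $R\Gamma(X,\cK\otimes\cL_j)$ is perfect. Thus $F\mapsto R\Hom(G,T_kF)$ is corepresented by a perfect complex. This proves the first assertion of (3). The two formulas follow from \eqref{delta} and $(\cK_y)^{\fS_y}=V_{\pi(y)}$.
\end{proof}

\section{Bundles $\xi_u$ on the moduli space of $\epsilon$-connections}\label{s:H}
Call a divisor \emph{even} if all its multiplicities are even. In this section we bound the cohomological dimension of $M$ and prove the following statement.

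\begin{Prop}\label{odd}
Let $u_1,\dots,u_m\in\bP^1$ with $m\le2d$. If $u_1+\dots+u_m$ is not even, then $R\Gamma(\cM,\xi_{u_1}\otimes\dots\otimes\xi_{u_m})=0$.
\end{Prop}

For generic $\bnu$ and $2d$ distinct points this is \cite[Conjecture 6.3]{Mat25}, proved in \cite{A01} for $n=4$ and in \cite{Mat25} for $n=5$. We need to allow the points to collide. For odd $m$ the statement is clear from the action of $\mu_2$, so we assume that $m$ is even.

\subsection{The $\Gm$-action}
Let $\cH$ be the stack of stable parabolic $\epsilon$-connections $(\epsilon,L,\nabla,\{l_i\})$ with trivialized determinant and $\epsilon\in\bA^1$. Here $\nabla(fe)=f\nabla e+\epsilon\, e\otimes\mathrm df$, and the residue at $t_i$ acts by $\epsilon\nu_i$ on $l_i$ and by $-\epsilon\nu_i$ on $L_{t_i}/l_i$. We use the following standard facts.

The stack $\cH$ is a $\mu_2$-gerbe over a quasi-projective variety $H$ \cite{Alf17}. The map $\epsilon\colon H\to\bA^1$ is smooth of relative dimension $2d$, because obstructions are dual to traceless endomorphisms. Its zero fiber $H_0$ is the moduli space of stable parabolic Higgs bundles $(L,\theta,\{l_i\})$. The Hitchin map
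\[
h=\det\theta\colon H_0\to B:=H^0(\bP^1,\Omega^{\otimes2}(D))\simeq\bA^d
\]
is proper \cite{Yok93}. The group $\Gm$ rescales $(\epsilon,\nabla)$, and $H\setminus H_0\simeq M\times\Gm$.

We grade cohomology groups so that the function $\epsilon$ has weight $1$. A tangent direction is said to have weight $j$ if its coordinate function does. The symplectic form of $H_0$ has weight $1$.

\begin{Lem}\label{fixed}
Every point of $H$ has a limit under $c\in\Gm$ as $c\to0$. At a fixed point with $\theta\ne0$, the bundle $L$ has weights $\pm\frac12$, and there are more than $d/2$ tangent directions of negative weight. All fibers of $h$ have dimension at most $d$.
\end{Lem}
\begin{proof}
If $(L,\{l_i\})$ is a stable parabolic bundle, the limit is this bundle with $\theta=0$. Otherwise take $L_0\subset L$ with $\Stab(L_0)<0$. It is not $\nabla$-invariant, so $\nabla$ induces a nonzero map $\theta\colon L_0\to L_0^{-1}\otimes\Omega^1(D)$. The Higgs bundle $(L_0\oplus L_0^{-1},\theta)$ is stable, since its only invariant line subbundle is $L_0^{-1}$. Conjugation by $\operatorname{diag}(c^{1/2},c^{-1/2})$ shows that it is the limit. In particular every fixed point with $\theta\ne0$ has this form.

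Put $a=\deg L_0$ and $I=\{i: l_i=L_0|_{t_i}\}$. The residue of $\theta$ must vanish for $i\in I$. So the fixed component is $\bP^r$ with $r=n-2-2a-|I|$. By the choice of the $w_i$, the inequality $\Stab(L_0)<0$ implies $2a+|I|\ge n/2$. Hence $r\le(d-1)/2$.

The deformation complex of the Higgs bundle has weights in $\{-1,0,1,2\}$, and the symplectic form pairs weight $j$ with weight $1-j$. The multiplicities of these four weights on the tangent space of $H_0$ are therefore $d-r,\ r,\ r,\ d-r$, and $d-r>d/2$.

At a fixed point with $\theta=0$ the weights are $0$ and $1$, each with multiplicity $d$. So the proper variety $h^{-1}(0)$ is covered by repelling sets of dimension $d$. The bound for all fibers follows by semicontinuity and rescaling.
\end{proof}

\begin{Lem}\label{weights}
Let $V$ be an equivariant vector bundle on $H$ or on $H_0$. For a fixed component $F$, let $v_F$ be the least weight of $V|_F$, and let $c_F$ be the number of tangent directions of negative weight. Then all weights in the cohomology of $V$ are at least $\min_F(v_F+c_F)$.
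\end{Lem}
\begin{proof}
The attracting sets of the fixed components are smooth affine fibrations over them, and they stratify the variety \cite{BB73}. It suffices to bound the weights in the local cohomology along the stratum of $F$. Let $N_+$ and $N_-$ be the bundles on $F$ of tangent directions of positive and of negative weight. Filter by the order of pole along the stratum and by the degree along its fibers. The resulting pieces are the cohomology groups on $F$ of
\[
V|_F\otimes\Sym N_+^\vee\otimes\Sym N_-\otimes\det N_- .
\]
Sections of $N_+^\vee$ are coordinates of positive weight, and sections of $N_-$ are dual to coordinates of negative weight. Both have weight at least $1$. Hence all weights are at least $v_F+c_F$.
\end{proof}

\begin{Lem}\label{cd}
We have $H^i(\cM,G)=0$ for all $i>d$ and all quasi-coherent sheaves $G$.
\end{Lem}
\begin{proof}
We may assume that $G$ is a coherent sheaf on $M$. Extend its pullback to $M\times\Gm$ to an equivariant coherent sheaf $\widetilde G$ on $H$ without $\epsilon$-torsion. It has a finite resolution by equivariant vector bundles, so the weights of $H^i(H,\widetilde G)$ are bounded below. For $i>d$ we have $H^i(H_0,\widetilde G|_{H_0})=0$, because $h$ is proper with fibers of dimension at most $d$. So multiplication by $\epsilon$ is surjective on $H^i(H,\widetilde G)$. As it raises weights, this group is zero. Now invert $\epsilon$.
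\end{proof}

\subsection{Spectral curves and the Poincar\'e sheaf}
Let $\varpi\colon(\bP^1)^m\to\bP^m$ be the quotient map and put $Z=u_1+\dots+u_m$. Let $W_Z$ be the fiber at $Z$ of the sheaf of anti-invariants $(\varpi_*L^{\boxtimes m})^{\rm sign}$. It is an equivariant vector bundle on $\cH$, and descends to $H$ since $m$ is even.

The local ring of $\varpi^{-1}(Z)$ at $(u_1,\dots,u_m)$ is the regular representation of the stabilizer of this point. By \eqref{formal}, on $\cM$ the bundle $L$ is constant along each formal disc. Therefore
\begin{equation}\label{W}
W_Z|_\cM\simeq\xi_{u_1}\otimes\dots\otimes\xi_{u_m}.
\end{equation}

We recall some results of Arinkin. Let $C$ be an integral projective curve in a smooth surface $S$, with a smooth point $o$ and compactified Jacobian $\overline J$. Let $\cF_0$ be the universal sheaf, trivialized along $o$ and regarded as a sheaf on $S\times\overline J$. Let
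\[
\Hilb^mS\xleftarrow{\ \psi\ }\widetilde{\Hilb}{}^mS\xrightarrow{\ \tau\ }S^m
\]
be the isospectral Hilbert scheme. The map $\psi$ is finite and flat, and $R\tau_*\cO=\cO$ \cite{Hai02,Sca09}.

\begin{Thm}[{\cite[Theorems A and C, \S4.1, \S6]{A13}}]\label{arinkin}
There is a Poincar\'e sheaf $\overline P$ on $\overline J\times\overline J$, flat over each factor, with the following properties.
\begin{itemize}
\item[(1)] $R\Gamma(\overline J,\overline P_G)=0$ for $G\not\simeq\cO_C$.
\item[(2)] If $\sum a_jo_j$ is a degree zero divisor on the smooth locus, then $\overline P_{G(\sum a_jo_j)}\simeq\overline P_G\otimes\bigotimes_j(\cF_0)_{o_j}^{\otimes a_j}$.
\item[(3)] The complex $(\psi_*L\tau^*\cF_0^{\boxtimes m})^{\rm sign}$ is a sheaf on $\Hilb^mC\times\overline J$. Locally over $\Hilb^mC$, it is the pullback of $\overline P$ under $\Xi\mapsto I_\Xi^\vee(-mo)$.
\end{itemize}
\end{Thm}

In \cite{A13} the last identification is made for $m\gg0$. The general case follows from (2), by adding to $\Xi$ distinct smooth points away from its support.

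\begin{Lem}\label{away}
If $m\le2d$ and $Z$ is not even, then $Rh_*W_Z$ vanishes on $B\setminus\{0\}$.
\end{Lem}
\begin{proof}
A nonzero $s\in B$ is not a square, since a square root would be a holomorphic $1$-form on $\bP^1$. So its spectral curve $C$, in the total space $S$ of $\Omega^1(D)$, is integral, and all Higgs bundles over $s$ are stable. The double cover $q\colon C\to\bP^1$ has $q_*\cO_C=\cO\oplus\cO(-d-1)$.

We first forget the lines $l_i$. Let $\cY'$ be the stack of traceless pairs $(L,\theta)$ with trivialized determinant, arbitrary residues and integral spectral curve. It is a $\mu_2$-gerbe over a relative compactified Jacobian \cite{BNR89}, and is Cohen--Macaulay of dimension $2d+n$ \cite{AIK77}. Let $\cY\subset\cY'$ be the preimage of $B\setminus\{0\}$. It is flat and proper over $B\setminus\{0\}$.

Let $\widetilde\cN\to\cN$ be the Springer resolution of the nilpotent cone of $\mathfrak{sl}_2$. Pulling back $\widetilde\cN^n\to\cN^n$ along the residue map $\cY'\to[\mathfrak{sl}_2/SL_2]^n$ gives the forgetful map $f$ from parabolic Higgs bundles with $s\ne0$ to $\cY$. Both pullbacks have the expected dimension $2d$, so they are Tor-independent. Hence $Rf_*\cO=\cO_\cY$. As $W_Z$ comes from $\cY$, it remains to show that $R\Gamma(\cY_s,W_Z)=0$ for each $s\ne0$.

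On $\cY_s$ we have $L=q_*\cF$, where $\cF$ has degree $d+1$. Choose an unramified fiber $o+o'$ of $q$. Then $\cF_0=\cF(-(d+1)o)\otimes\cF_o^{-1}$. The trivialization of $\det L$ gives $\cF_o\otimes\cF_{o'}\simeq\cO$, so $\cF_o^{\otimes m}\simeq(\cF_0)_{o'}^{\otimes(-m/2)}$. The twist by $(d+1)o$ is trivial near any finite subset of $C$. By (2) and (3) of Theorem \ref{arinkin}, the sheaf
\[
Q:=(\psi_*L\tau^*\cF^{\boxtimes m})^{\rm sign}
\]
is, locally over $\Hilb^mC$, the pullback of $\overline P$ under $\Xi\mapsto I_\Xi^\vee\otimes q^*\cO(-m/2)$.

By (1), the complex $R\Gamma(\cY_s,Q)$ is supported on the divisors $\Xi\in|q^*\cO(m/2)|$. Since $m/2\le d$, every such divisor is pulled back from $\bP^1$, and $q_*\Xi$ is even. Push forward along $\Hilb^mS\to\Sym^mS\to\bP^m$. Because $R\tau_*\cO=\cO$, the result is $R\Gamma(\cY_s,(\varpi_*L^{\boxtimes m})^{\rm sign})$. It is supported on the closed set of even divisors, so its fiber at $Z$ vanishes.
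\end{proof}

\subsection{Calculation of the cohomology over $\cM$}
\begin{proof}[Proof of Proposition \ref{odd}]
By Lemma \ref{away} and properness of $h$, the complex $Rh_*W_Z$ has cohomology of finite length. Grothendieck duality for $h$ and local duality on $B$ give an equivariant isomorphism
\[
H^i(H_0,W_Z)^*\simeq H^{2d-i}(H_0,W_Z^\vee\otimes\omega_{H_0}).
\]
The bundle $\omega_{H_0}$ has a generator of weight $d$. So if the weight $j$ occurs in $H^\bullet(H_0,W_Z)$, then $-j-d$ occurs in $H^\bullet(H_0,W_Z^\vee)$.

At a fixed point with $\theta=0$, the bundles $W_Z$ and $W_Z^\vee$ have weight $0$. At the other fixed points their weights are at least $-m/2\ge-d$. By Lemmas \ref{fixed} and \ref{weights}, both $j$ and $-j-d$ are greater than $-d/2$. This is impossible, so $R\Gamma(H_0,W_Z)=0$.

Consequently $\epsilon$ acts invertibly on $H^\bullet(H,W_Z)$. The weights of this space are bounded below, so it is zero. Invert $\epsilon$ and use \eqref{W}.
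\end{proof}

\section{Skyscraper sheaves on $\cM$ and orthogonality}\label{s:R}
Proposition \ref{odd} says nothing about bundles such as $\Sym^2\xi_u$ or $l_i^{\otimes2}$. In this section we first prove completeness by an inversion formula. We then use the same formula, with Lemma \ref{fibers}, to treat these remaining bundles.

\subsection{A resolution of skyscraper sheaves}
Fix a point $\sigma$ of $\cM$, with bundle $L_\sigma$. Let $\cK_\sigma^\vee$ be the minimal extension of the dual connection to a $D_{-\bnu}$-module on $X$. Then $\cK_\sigma^\vee\otimes\cK$ is a family of untwisted $D$-modules. With de Rham complexes starting in degree $0$, put
\[
C_\sigma:=R\Gamma_{dR}(X,\cK_\sigma^\vee\otimes\cK)\in\cD_{qc}(\cM)^-.
\]

\begin{Lem}\label{C}
The complex $C_\sigma$ is perfect of Tor-amplitude $[0,2]$, and has a perfect symmetric pairing $C_\sigma\otimes C_\sigma\to\cO[-2]$. Away from $\sigma$ it is $E[-1]$, where $E$ is a symplectic vector bundle of rank $2d-2$. The sheaf $H^2(C_\sigma)$ has length one.
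\end{Lem}
\begin{proof}
Write sections of $\mathcal Hom(L_\sigma,L)(*D)$ as matrices using \eqref{formal}. By \eqref{K}, $Rp_*(\cK^\vee_\sigma\otimes\cK)$ is the subsheaf of matrices whose diagonal entries are regular at each $t_i$. Its de Rham complex contains
\begin{equation}\label{log}
\mathcal P\xrightarrow{\ \nabla\ }\mathcal P'\otimes\Omega^1(D).
\end{equation}
Here $\mathcal P$ is the sheaf of maps $L_\sigma\to L$ preserving the lines $l_i$, and $\mathcal P'\subset\mathcal P$ consists of the maps which vanish on the associated graded fibers. The inclusion is a quasi-isomorphism. Indeed, it is an equality on the diagonal entries, and on the other entries $\nabla$ acts by the operators $z\partial_z\pm2\nu_i$, which multiply each monomial by a nonzero constant.

Thus $C_\sigma$ is perfect of Tor-amplitude $[0,2]$. By Riemann--Roch its rank is $8-2n=-(2d-2)$. The polarization of the determinant is a horizontal symmetric form on $\mathcal Hom(L_\sigma,L)$, and identifies $\mathcal P'(D)$ with $\mathcal P^\vee$. Cup product and Serre duality give the pairing.

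The zeroth cohomology of the fiber at $\sigma'$ is the space of morphisms of parabolic connections $\sigma\to\sigma'$. By stability it is zero if $\sigma'\not\simeq\sigma$, and one-dimensional otherwise. By duality the same holds for the second cohomology. This proves the second assertion, and shows that $H^2(C_\sigma)$ is locally $\cO_\Gamma$ for a finite subscheme $\Gamma\subset M$ supported at $\sigma$. By duality again, the resulting map $H^2(C_\sigma)\to\cO_\Gamma$ is a morphism from the constant family $\sigma$ to the universal family over $\Gamma$. It is nonzero at the closed point, hence an isomorphism. So $\Gamma\to M$ is constant, and $\Gamma$ is a reduced point.
\end{proof}

\begin{Prop}\label{resolution}
Contraction with the pairing fits into an exact triangle
\[
\cO_\sigma[-2d]\longrightarrow\Sym^dC_\sigma\longrightarrow(\Sym^{d-2}C_\sigma)[-2],
\]
where $\cO_\sigma\in\cD$ is the sheaf of length one at $\sigma$, and $\Sym^{-1}:=0$.
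\end{Prop}
\begin{proof}
Let $G$ be the fiber of the contraction. Away from $\sigma$ the contraction is a shift of $\bigwedge^dE\to\bigwedge^{d-2}E$. This is an isomorphism, since $E$ is symplectic of rank $2(d-1)$. So $G$ is supported at $\sigma$.

The complex $G$ has Tor-amplitude in $[0,2d]$, and $\cM$ is smooth of dimension $2d$. By the acyclicity lemma, $G$ is concentrated in degree $2d$. The third term lies in degrees $\le2d-2$. Hence $H^{2d}(G)=\Sym^dH^2(C_\sigma)=\cO_\sigma$.
\end{proof}

For $F\in\cD$, the K\"unneth formula gives
\[
I_k(F):=R\Gamma(\cM,F\otimes\Sym^kC_\sigma)=R\Gamma_{dR}\bigl(X^k,(\cK^\vee_\sigma)^{\boxtimes k}\otimes T_kF\bigr)^{\fS_k}.
\]
Proposition \ref{resolution} therefore expresses the fiber $F_\sigma$ through $T_dF$ and $T_{d-2}F$, by an exact triangle
\begin{equation}\label{inversion}
F_\sigma[-2d]\longrightarrow I_d(F)\longrightarrow I_{d-2}(F)[-2].
\end{equation}
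For $d=1$, all terms with index $d-2$ are understood to be zero.

\subsection{Completeness}
\begin{proof}[Proof of Proposition \ref{complete}]
For $u\notin D$, the bundle $\cO$ is a direct summand of $\xi_u\otimes\xi_u$. So the fiber of $T_{d-2}F$ at $y$ is a direct summand of the fiber of $T_dF$ at $(y,u,u)$. Hence $T_dF=0$ implies $T_{d-2}F=0$. By \eqref{inversion} all geometric fibers of $F$ vanish, and $F=0$.
\end{proof}

\subsection{Orthogonality}
\begin{Lem}\label{reduced}
If $x=x_1+\dots+x_d$ consists of distinct points outside $D$, then $R\Gamma(\cM,V_x\otimes V_x)$ is one-dimensional.
\end{Lem}
\begin{proof}
Each $\cK_y$ is a direct summand of $\bigotimes_j\xi_{p(y_j)}$. By Proposition \ref{odd}, $T_{d-2}V_x=0$, and $T_dV_x$ is supported on the free $\fS_d$-orbit of $(x_1,\dots,x_d)$. Its fiber there is $R\Gamma(\cM,V_x\otimes V_x)$. By Kashiwara's lemma, \eqref{inversion} becomes
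\[
(V_x)_\sigma\simeq(V_x)_\sigma^\vee\otimes R\Gamma(\cM,V_x\otimes V_x).
\]
Compare dimensions.
\end{proof}

Since $V_x\otimes V_x=\bigotimes_j(\cO\oplus\Sym^2\xi_{x_j})$, it follows that $R\Gamma(\cM,\cO)$ consists of the scalars, and that
\begin{equation}\label{sym2}
R\Gamma\Bigl(\cM,\bigotimes_{j\in J}\Sym^2\xi_{x_j}\Bigr)=0\qquad\text{for }\emptyset\ne J\subset\{1,\dots,d\}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{orth}]
The bundle $V_x^\vee\otimes V_y$ is a direct sum of bundles $V_z$ with $\deg z\le2d$. The summand with $z=0$ occurs once if $x=y$, and does not occur otherwise. So we must show that $R\Gamma(\cM,V_z)=0$ for $z\in X_m$ and $0<m\le2d$. We may assume that $m$ is even.

Let $U\subset X_m\times(\bP^1\setminus D)^{2d-m}$ be the open set of tuples $(z,u_1,\dots,u_{2d-m})$ such that no $u_j$ lies in the support of $z$. Apply $\rho_m$ to the first $m$ variables of $T_{2d}\cO$, and restrict to $U$. We obtain a complex $N$ of twisted $D$-modules with fibers
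\[
N_{(z,u)}=R\Gamma(\cM,V_z\otimes\xi_{u_1}\otimes\dots\otimes\xi_{u_{2d-m}}).
\]
These lie in degrees $\ge0$. The complex $N$ itself lies in degrees $\le d$, by Lemma \ref{cd} and because direct image along a finite map is right exact.

Suppose $N\ne0$. By Lemma \ref{fibers}(3), it has a nonzero fiber at a point $(z,u)$ of codimension at most $d$. As $\dim U=2d$, the residue field of this point has transcendence degree at least $d$. On the other hand, the divisor $z+\sum u_j$ is even by Proposition \ref{odd}, so its support has at most $d$ points. It must therefore be $2x_1+\dots+2x_d$ with algebraically independent $x_j$. In particular the $x_j$ are distinct and outside $D$.

By the definition of $U$, we have $z=\sum_{j\in J}2x_j$ with $J\ne\emptyset$, and the $u_j$ are the remaining points taken twice each. Then $N_{(z,u)}=0$ by \eqref{sym2}, a contradiction. Hence $N=0$.

For any $z\in X_m$, choose the $u_j$ equal in pairs. Then $R\Gamma(\cM,V_z)$ is a direct summand of $N_{(z,u)}=0$.
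\end{proof}

\section{The compactified Radon transform and the Langlands correspondence}\label{s:L}
In this section $\bnu$ is generic. We compare the schemes $X_k$ with $P_{-1}$ and with $P^\vee$.

\subsection{Radon transform}
We use the following standard observation. Suppose the stabilizer of a point of a quotient stack contains a copy of $\Gm$ on which the twist is not an integer. Then every twisted $D$-module has zero fiber at that point. So removing a closed set of such points does not change the derived category.

\begin{proof}[Proof of Theorem \ref{radon}]
Put $k=d-2j$ and $E=\cO(j)\oplus\cO(-1-j)$. Let $(u_i,v_i)$ be coordinates on $E_{t_i}$ adapted to this splitting. Evaluation at the $t_i$ embeds $W:=H^0(\bP^1,\cO(2j+1))$ in $\bC^n$. The group $W\rtimes T$, where $T=\Gm\times\Gm^n$, acts on $\bA^{2n}$ by
\[
b\cdot(u_i,v_i)=(u_i+b_iv_i,\,v_i),\qquad (c,c_1,\dots,c_n)\cdot(u_i,v_i)=(cc_iu_i,\,c_iv_i).
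\]
Indecomposable quasi-parabolic bundles have only scalar automorphisms \cite[Proposition 3.1]{LS15}. So $P_{-1}^{(j)}$ is an open substack of $[\bA^{2n}/W\rtimes T]$. Writing $[f]$ for the character by which $T$ scales a coordinate $f$, the twist is
\[
\lambda=-\sum\nu_i([u_i]+[v_i]).
\]

At a point outside $P_{-1}^{(j)}$, either some $(u_i,v_i)$ is zero, or after acting by $W$ we have $u_iv_i=0$ for all $i$. In the first case the $i$-th factor of $\Gm^n$ fixes the point, and $\lambda$ equals $-2\nu_i$ on it. In the second case a one-parameter subgroup with all $c_i\in\{1,c^{-1}\}$ fixes the point, and $\lambda$ equals $\sum\pm\nu_i$ on it. Hence $\cD(P_{-1}^{(j)},D_\lambda)$ is the twisted derived category of the whole quotient stack.

Since $W$ is unipotent, this is a full subcategory of the twisted $T$-equivariant derived category of $\bA^{2n}$. It consists of the complexes on whose cohomology the vector fields $\sum b_iv_i\partial_{u_i}$, $b\in W$, act locally nilpotently.

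Apply the Fourier transform in the variables $u_i$, with dual variables $a_i$. Up to an integral character, the twist becomes $\sum\nu_i([a_i]-[v_i])$. The vector fields become the functions $\sum b_ia_iv_i$. So our subcategory becomes that of complexes supported where $(a_iv_i)_i\in W^\perp$.

By the same two stabilizer computations, we may remove the points where some $(a_i,v_i)$ is zero, and those where all $a_iv_i$ are zero. On the remaining open set $T$ acts freely and the map $(a,v)\mapsto(a_iv_i)_i$ is smooth. By Kashiwara's lemma, we obtain twisted $D$-modules on
\[
\bigl\{(a,v)\ :\ (a_i,v_i)\ne0\text{ for all }i,\ \ (a_iv_i)_i\in W^\perp\setminus\{0\}\bigr\}/T .
\]

The residue theorem identifies $W^\perp$ with $H^0(\bP^1,\Omega^1(D)(-2j-1))=H^0(\bP^1,\cO(k))$. Its coordinate hyperplanes correspond to the $Z_i$. The quotient of $\bA^2\setminus\{0\}$ by $\Gm$ with weights $(-1,1)$ is the line with doubled origin. Therefore the displayed quotient is $X_k$, with $Z_i^+=\{a_i=0\}$ and $Z_i^-=\{v_i=0\}$. The twist is $\sum\nu_i([Z_i^+]-[Z_i^-])$ up to the class of a line bundle, which does not affect the category.
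\end{proof}

\subsection{Grothendieck groups}
For any TDO ring on one of our smooth schemes $Y$, the compact objects of the derived category are the bounded coherent complexes. The functor $D\otimes_\cO-$ identifies their Grothendieck group with $G_0(Y)$. This is Quillen's theorem \cite[\S6]{Qu73} for affine $Y$, and the general case follows by Mayer--Vietoris in $K$-theory.

\begin{Lem}\label{ranks}
We have
\[
\rk G_0(X_k)=\sum_{i=0}^k\binom ni(k+1-i),\qquad \rk G_0(P^\vee)\le(d+1)+nd .
\]
In particular, $\rk G_0(P^\vee)<\rk G_0(X_d)$ for $n\ge5$.
\end{Lem}
\begin{proof}
Let $Y'$ be obtained by doubling a noetherian scheme $Y$ along a closed subset $Z$. Then $Y$ is open in $Y'$ with complement $Z$. Pullback along $Y'\to Y$ splits the localization sequence in all degrees, so $G_0(Y')=G_0(Y)\oplus G_0(Z)$.

Doubling the hyperplanes one at a time gives $G_0(X_k)=\bigoplus_IG_0(\bigcap_{i\in I}Z_i)$. The intersection is $\bP^{k-|I|}$, or empty if $|I|>k$. Doubling once along their union gives $G_0(P^\vee)=G_0(\bP^d)\oplus G_0(\bigcup Z_i)$. The last group is a quotient of $\bigoplus_iG_0(Z_i)$, which has rank $nd$.
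\end{proof}

\begin{proof}[Proof of Theorem \ref{false}]
(1) An equivalence preserves compact objects. By Lemma \ref{ranks}, it suffices to show that the two other Grothendieck groups surject onto $G_0(X_d)$.

The group $G_0(P_{-1})$ surjects onto $G_0$ of the open stratum $P_{-1}^{(0)}$. The latter is isomorphic to $G_0(X_d)$ by Theorem \ref{radon}.

The functor $\Psi_d$ preserves compact objects, since its right adjoint commutes with direct sums. Taking left adjoints in \eqref{units} gives $\Psi_dT_d^L\simeq\rho_d$. Given a coherent sheaf $G$ on $X_d$, extend $\pi^*G\otimes\omega_\pi^{-1}$ to an equivariant coherent sheaf $G'$ on $X^d$. Duality for $\pi$ gives
\[
R\Hom(D_\bnu^{\boxtimes d}\otimes G',\iota_dN)=R\Hom_\cO(\pi_*\pi^*G,N)^{\fS_d}=R\Hom_\cO(G,N).
\]
So $\Psi_d$ takes the compact object $T_d^L(D_\bnu^{\boxtimes d}\otimes G')$ to $D_\bnu\otimes G$. This is the required surjectivity for $\cD\simeq\cD_{qc}(\cM)^\pm$.

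(2) Both $\Psi_d$ and restriction to the open set $P^\vee$ have fully faithful right adjoints. So their composite $L'$ is a Verdier localization. For $n=5$, the complement $X_2\setminus P^\vee$ consists of the twenty points $t_i^++t_j^-$, $i\ne j$. By Theorem \ref{main}, the kernel of $L'$ is generated by the images under $\Phi_2$ of the delta modules at these points, together with $\Phi_0(\bC)=\cO_\cM$. Up to shift, these are the $21$ line bundles in the statement. They are compact, exceptional and mutually orthogonal by Proposition \ref{orth}.
\end{proof}

\begin{Rem}
For $n=5$, the Grothendieck groups of the two components in Theorem \ref{main} have ranks $23$ and $1$. Their sum is the Euler characteristic of $H_0$, whose fixed locus is a quartic del Pezzo surface together with sixteen points.
\end{Rem}

\subsection{Relation with the tamely ramified correspondence}
Arinkin's conjecture \cite[\S2]{A01} compares $\cD_{qc}(\cM)^-$ with twisted $D$-modules on $P_{-1}$. It is not contradicted by Theorem \ref{false}. The strata $P_{-1}^{(j)}$ give a semiorthogonal decomposition of $\cD(P_{-1},D_\lambda)$. By Theorems \ref{main} and \ref{radon}, the category $\cD_{qc}(\cM)^-$ has a decomposition with the same components in the same order. We do not compare the gluing functors here. In these terms, the $d$-th symmetric product detects the component of the open stratum, and its restriction to $P^\vee$ detects only a proper quotient of that component when $n\ge5$.

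\end{document}
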